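\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[width=16.00cm, height=23.00cm]{geometry}
\usepackage{mathptmx}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\allowdisplaybreaks

\title{Sums of sines and the failure of Bohr's theorem\\ for general Dirichlet series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the exponents in two extremal problems which come from Bohr's work on the uniform convergence of general Dirichlet series $\sum a_ne^{-\lambda_ns}$. First, every sum of $n$ sines with positive frequencies has uniform norm at least $n^{2/3-o(1)}$. This matches a construction of Bourgain, so the exponent in Bohr's sine problem is $2/3$. Second, a polynomial with $n$ terms which is bounded by $1$ on the unit disc may have a partial sum of size $n^{1/2-o(1)}$. As a consequence, for $L=\limsup(\log n)/\lambda_n$, the largest possible distance between the abscissas of boundedness and of uniform convergence is $L/2$. For series with real coefficients and few changes of sign, the largest possible distance between the abscissas of bounded continuation and of convergence is $L/3$.
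\end{abstract}

\section{Introduction}

Let $\lambda=(\lambda_n)$ be a frequency, that is, a sequence of non-negative real numbers increasing strictly to infinity. A basic question about a Dirichlet series $D=\sum a_ne^{-\lambda_ns}$ is to what extent its convergence can be read off from the function it represents. For ordinary series, where $\lambda=(\log n)$, Bohr \cite{Bohr13} gave a complete answer as far as uniform convergence is concerned: the abscissa $\sigma_u(D)$ of uniform convergence equals the abscissa $\sigma_b^{\ext}(D)$ up to which the limit function has a bounded holomorphic extension. A frequency with this property is said to satisfy `Bohr's theorem'.\\

The modern theory depends heavily on this property. Defant, Fern\'andez-Vidal, Schoolmann and Sevilla-Peris \cite{DFSS} proved that it is equivalent to the space $\mathcal{D}_{\infty,+}(\lambda)$ being complete, to its being barrelled, and to its coincidence with the Hardy space $\mathcal{H}_{\infty,+}(\lambda)$. Sufficient conditions are due to Bohr, Landau \cite{Landau} and Bayart \cite{Bayart}, and the first counterexamples are due to Neder \cite{Neder} (see also \cite{Schoolmann}). Here we ask how badly Bohr's theorem can fail. The natural unit of length is
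\[
L(\lambda)=\limsup_{n\to\infty}\frac{\log n}{\lambda_n},
\]
and Parseval's identity gives $\sigma_u(D)\le\sigma_b^{\ext}(D)+L(\lambda)/2$. The problem is to find the best constant in this inequality.\\

The link between this question and polynomials with few terms goes back to Bohr \cite{Bohr52}, and leads to two finite problems. The first one asks how large a partial sum of $\sum_{j=1}^nc_jz^{m_j}$ can be, if the polynomial is bounded by $1$ on the unit disc and nothing is assumed about its degree. Parseval's identity gives the bound $\sqrt n$. The classical way to produce large partial sums is Fej\'er's, and it starts from a sine polynomial with positive coefficients and small norm. This gives the second problem, known as `Bohr's sine problem', which asks for the order of
\[
M(n)=\inf_{0<k_1<\dots<k_n}\ \max_{t\in\R}\Big|\sum_{j=1}^n\sin k_jt\Big|\qquad(k_j\in\mathbb{N}).
\]
Trivially $M(n)\ge\sqrt{n/2}$, and Konyagin \cite{Konyagin} improved this by a factor of logarithmic size. Bourgain \cite{Bourgain} showed by a random construction that $M(n)\le Cn^{2/3}$ (see also \cite{Kahane,Kolountzakis}, and \cite{AFL} for an application to spectral measures). His sums yield partial sums of size $n^{1/3}$, and hence place the best constant above between $1/3$ and $1/2$. To our knowledge these are the best exponents in the literature.\\

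We find the exponent in both problems. In Theorem~\ref{thm:sine} we show that Bourgain's construction is essentially optimal:
\[
M(n)\ \ge\ n^{2/3}\exp\big(-C\sqrt{\log n}\,(\log\log n)^2\big).
\]
The result allows real frequencies and arbitrary non-negative coefficients, so Fej\'er's method can never give more than the exponent $1/3$. Nevertheless, in Theorem~\ref{thm:partial} we construct polynomials with $n$ terms, bounded by $1$, having a partial sum of size
\[
\sqrt n\,\exp\big(-C(\log n)^{2/3}\log\log n\big).
\]
We do not know the true size of the subpolynomial factor in either result.\\

For Dirichlet series these factors do not matter, and we obtain exact constants. By Theorem~\ref{thm:gap} the distance $L(\lambda)/2$ is attained, and it suffices to perturb any given frequency by a null sequence. In particular, there are $\lambda_n=\log n+o(1)$ and a $\lambda$-Dirichlet series whose limit function extends boundedly to $[\re>0]$, although the series diverges at every point of $[\re<1/2]$. This is a counterpart for Bohr's theorem of the result of Bohnenblust and Hille \cite{BH} on absolute convergence. On the other hand, Theorem~\ref{thm:signs} shows that for real coefficients with subexponentially many changes of sign the best constant is $1/3$.\\

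Let us describe the proofs. For the sine problem we show that, if a sum of sines is small, then adding its frequencies to a finite set of moderate size enlarges this set by a large factor. Since addition is commutative, this cannot be repeated very often. The count behind this last step is the one in Alon's bound for the rank of a perturbed identity matrix \cite{Alon}. To prove the expansion we attach `digits' to real numbers, in such a way that adding a frequency changes them very little in the Euclidean norm, and that the leading change shows the sign of the frequency. Here we use Hellinger affinities as in Kakutani's work on product measures \cite{Kakutani}. The leading sign is then detected with Chebyshev polynomials, in the spirit of Nisan and Szegedy \cite{NS}. The polynomials with large partial sums are built on a tree from random linear tests, an idea familiar from randomised protocols for comparing two integers \cite{Nisan}. The passage from polynomials to Dirichlet series follows the block construction of Neder and Bohr.

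\section{Preliminaries}

We fix notation and state the known results that we use. The letter $C$ denotes absolute constants which may change from line to line.

\subsection{Dirichlet series}

We write $\sigma_c(D)$, $\sigma_u(D)$ and $\sigma_a(D)$ for the abscissas of pointwise, uniform and absolute convergence of $D=\sum a_ne^{-\lambda_ns}$. Further, $\sigma_b(D)$ is the infimum of all $\sigma$ such that $D$ converges to a bounded function on $[\re>\sigma]$. If $D$ converges somewhere, then $\sigma_b^{\ext}(D)$ is the infimum of all $\sigma$ such that the limit function has a bounded holomorphic extension to $[\re>\sigma]$. Thus
\[
\max\{\sigma_c(D),\sigma_b^{\ext}(D)\}\le\sigma_b(D)\le\sigma_u(D)\le\sigma_a(D).
\]
The space $\mathcal{D}_\infty^{\ext}(\lambda)$ consists of the somewhere convergent series whose limit function has a bounded holomorphic extension $f$ to $[\re>0]$, and $\mathcal{D}_\infty(\lambda)$ of those among them which converge on $[\re>0]$. By \cite[Proposition~3.4]{Schoolmann} the Riesz means of every $D\in\mathcal{D}_\infty^{\ext}(\lambda)$ satisfy
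\begin{equation}\label{eq:riesz}
\sup_{x>0}\ \sup_{t\in\R}\Big|\sum_{\lambda_n<x}a_n\Big(1-\frac{\lambda_n}{x}\Big)e^{-i\lambda_nt}\Big|\le C\|f\|_\infty .
\end{equation}
Taking mean squares and letting $x\to\infty$ we get $\sum|a_n|^2<\infty$. Since $\sum e^{-\sigma\lambda_n}<\infty$ for $\sigma>L(\lambda)$, the Cauchy--Schwarz inequality and a translation give the classical estimate
\begin{equation}\label{eq:half}
\sigma_a(D)\le\sigma_b^{\ext}(D)+\frac{L(\lambda)}2
\end{equation}
for every somewhere convergent $D$, provided $L(\lambda)<\infty$.

\subsection{Fourier analysis}

We denote by $B(\R^N)$ the algebra of all functions $\Phi(y)=\int e^{i\xi\cdot y}\,d\nu(\xi)$, where $\nu$ is a complex measure on $\R^N$, and by $\|\Phi\|_B$ the total variation of $\nu$. This norm is submultiplicative, dominates the supremum norm, and is invariant under complex conjugation (see \cite[Chapter~1]{Rudin}). For $\varphi\in B(\R)$ and every finite sum we have
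\begin{equation}\label{eq:mult}
\sup_t\Big|\sum a_j\varphi(\lambda_j)e^{i\lambda_jt}\Big|\le\|\varphi\|_B\,\sup_t\Big|\sum a_je^{i\lambda_jt}\Big|.
\end{equation}
The triangle function $(1-|x|)_+$ and all its translates and dilates have norm $1$ in $B(\R)$.\\

We need the Rademacher--Menshov inequality \cite[Chapter~XIII]{Zygmund} in the following form: for distinct integers $m_1,\dots,m_n$ and the normalised measure on the circle $\mathbb{T}$,
\begin{equation}\label{eq:RM}
\int_{\mathbb{T}}\max_{N\le n}\Big|\sum_{j=1}^Nc_j\zeta^{m_j}\Big|^2d\zeta\le C\log^2(2n)\sum_{j=1}^n|c_j|^2 .
\end{equation}
Finally, Bourgain's theorem (\cite{Bourgain}, \cite[p.~79]{Kahane}) states that for every $n$ there are integers $0<k_1<\dots<k_n$ with
\begin{equation}\label{eq:bourgain}
\max_{t\in\R}\Big|\sum_{j=1}^n\sin k_jt\Big|\le Cn^{2/3}.
\end{equation}

\section{Sums of sines}

This section is devoted to our first main result.

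\begin{theorem}\label{thm:sine}
There is $C>0$ such that for all $n\ge3$, all real numbers $\lambda_1,\dots,\lambda_n>0$ and all $a_1,\dots,a_n\ge0$
\[
\sum_{j=1}^na_j\le n^{1/3}\exp\big(C\sqrt{\log n}\,(\log\log n)^2\big)\,\sup_{t\in\R}\Big|\sum_{j=1}^na_j\sin\lambda_jt\Big|.
\]
\end{theorem}

Taking $a_j=1$ and recalling \eqref{eq:bourgain} we obtain the exponent in Bohr's sine problem.

\begin{corollary}
$M(n)=n^{2/3+o(1)}$ as $n\to\infty$.
\end{corollary}

The proof of the theorem rests on Propositions~\ref{prop:sign} and~\ref{prop:digits}, which are independent of each other and are connected by the following notion. We say that $y\in\R^N$ is \emph{positively led} if there is an index $j$ such that
\[
\tfrac12\le y_j\le2\qquad\text{and}\qquad y_k\ge-\tfrac14\ \text{ for all }k>j.
\]
We write $|y|$ for the Euclidean norm.

\subsection{Leading signs}

We first show that on a Euclidean ball the leading sign can be detected by a function of small norm in $B(\R^N)$. We will have $N\le n$ and $d$ of order $\log n$, so it is essential that the bound is subexponential in $d$.

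\begin{proposition}\label{prop:sign}
For all $N\in\mathbb{N}$ and $d\ge2$ there is $\Phi\in B(\R^N)$ with
\[
\|\Phi\|_B\le\big(d\log(3N)\big)^{C\sqrt d\,\log d}
\]
and the following property. If $|y|^2\le d$, then $\re\Phi(y)\ge1$ whenever $y$ is positively led, and $\re\Phi(y)\le-1$ whenever $-y$ is positively led.
\end{proposition}

Fix once and for all a smooth function $g\colon\R\to[0,1]$ which is supported in $[1/4,3]$ and equals $1$ on $[1/2,2]$. We begin by approximating additive functions.

\begin{lemma}\label{lem:additive}
Let $d\ge2$, $0<\eta\le1$ and $c_1,\dots,c_N\in\mathbb{C}$ with $|c_j|\le1$. Then there is $\Lambda\in B(\R^N)$ with $\|\Lambda\|_B\le Cd^2/\eta$ and
\[
\Big|\Lambda(y)-\sum_{j=1}^Nc_jg(y_j)\Big|\le\eta\qquad\text{whenever }|y|^2\le d.
\]
\end{lemma}

\begin{proof}
Splitting the coefficients into four parts, we may assume that $0\le c_j\le1$. Write $g(u)=\int e^{i\theta u}h(\theta)\,d\theta$ with a Schwartz function $h$. Since $g(0)=g'(0)=0$,
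\[
\sum_jc_jg(y_j)=\int_\R\psi_\theta(y)h(\theta)\,d\theta,\qquad\text{where}\quad\psi_\theta(y)=\sum_jc_j\big(e^{i\theta y_j}-1-i\theta y_j\big).
\]
We have $\re\psi_\theta\le0$ and $|\psi_\theta(y)|\le\theta^2|y|^2/2$. For $\delta>0$ the function $e^{\delta\psi_\theta}$ is the characteristic function of the vector $(\theta(X_j-\delta c_j))_j$, where the $X_j$ are independent Poisson variables with means $\delta c_j$. So it has norm $1$ in $B(\R^N)$, and
\[
\Lambda=\int_\R\frac{e^{\delta\psi_\theta}-1}{\delta}\,h(\theta)\,d\theta
\]
has norm at most $2\|h\|_1/\delta$. As $|e^z-1-z|\le|z|^2/2$ for $\re z\le0$, the error for $|y|^2\le d$ is at most $\frac18\delta d^2\int\theta^4|h(\theta)|\,d\theta$. It remains to take for $\delta$ a small constant multiple of $\eta/d^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sign}]
Let $\chi_r$, $0\le r<2N$, be the characters of $\Z/2N\Z$. On the functions $\Psi(y,j)=\sum_r\Psi_r(y)\chi_r(j)$ with $\Psi_r\in B(\R^N)$ we consider the norm $\|\Psi\|=\sum_r\|\Psi_r\|_B$, which again is submultiplicative and invariant under conjugation. The indicator function of $\{1,\dots,N\}$ in $\Z/2N\Z$ has an expansion $\sum_r\beta_r\chi_r$ with $1\le\beta:=\sum_r|\beta_r|\le C\log(3N)$. Hence for $1\le j\le N$
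\[
G(y,j):=\sum_{k>j}g(-y_k)=\sum_r\beta_r\,\overline{\chi_r(j)}\sum_{k=1}^N\chi_r(k)g(-y_k).
\]
We apply Lemma~\ref{lem:additive} with $\eta=1/(4\beta)$ to each inner sum, and take the real part of the result. This gives a real valued function $\widetilde G$ with
\[
\|\widetilde G\|\le Cd^2\beta^2\qquad\text{and}\qquad|\widetilde G(y,j)-G(y,j)|\le\tfrac14\quad\text{for }|y|^2\le d,\ 1\le j\le N.
\]
Put $m=16d$ and $p=\lceil\sqrt m\,\log_2(4\sqrt m)\rceil$. With the Chebyshev polynomial $T_p$ define
\[
Q(u)=\frac1{4m}\,T_p\Big(1+\frac{3/4-u}{m}\Big)^2 .
\]
Then $Q\ge0$ on $\R$, and $Q\le1/(4m)$ on $[3/4,m+1]$. Moreover $Q\ge1$ on $(-\infty,1/4]$, because $T_p(x)\ge\frac12(1+m^{-1/2})^p\ge2\sqrt m$ for $x\ge1+1/(2m)$. Consider
\[
\Theta(y)=\sum_{j=1}^Ng(y_j)\,Q\big(\widetilde G(y,j)\big),
\]
and let $|y|^2\le d$, so that at most $m$ coordinates of $y$ have modulus $\ge1/4$. If $y$ is positively led with index $j$, then $g(y_j)=1$ and $G(y,j)=0$, and therefore $\Theta(y)\ge1$. If $-y$ is positively led with index $j_0$, then $g(y_j)=0$ for $j\ge j_0$, while $1\le G(y,j)\le m$ for $j<j_0$. In this case $\Theta(y)\le1/4$.

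The moduli of the coefficients of $T_p$ add up to at most $3^p$. Hence $Q(\widetilde G)=\sum_r\Psi_r\chi_r$ with
\[
\sum_r\|\Psi_r\|_B\le W_0:=(Cd^2\beta^2)^{2p}.
\]
Now $\Theta(y)=\sum_r\Psi_r(y)\sum_j\chi_r(j)g(y_j)$, and we apply Lemma~\ref{lem:additive} once more to the inner sums, this time with $\eta=1/(8W_0)$. We get $\widetilde\Theta\in B(\R^N)$ with $\|\widetilde\Theta\|_B\le Cd^2W_0^2$ and $|\widetilde\Theta(y)-\Theta(y)|\le1/8$ for $|y|^2\le d$. The function $\Phi=4\widetilde\Theta-5/2$ has all the required properties.
\end{proof}

\subsection{Digits}

Let $\lambda_1,\dots,\lambda_n>0$, and let $\Gamma$ be the subgroup of $\R$ they generate. The \emph{scale} of a number $\lambda>0$ is the integer $k$ with $2^k\le\lambda<2^{k+1}$. Let $k_1<\dots<k_N$ be the different scales of $\lambda_1,\dots,\lambda_n$; in particular $N\le n$.

\begin{proposition}\label{prop:digits}
For every finite non-empty set $S\subset\Gamma$ there is a map $\Delta\colon\Gamma\to\R^N$ with the following properties.
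\begin{enumerate}[(i)]
\item\label{dig1} For every $\lambda\in\{\pm\lambda_1,\dots,\pm\lambda_n\}$
\[
\frac1{|S|}\sum_{x\in S}\exp\Big(\frac{|\Delta(x+\lambda)-\Delta(x)|^2}{48}\Big)\le4\sqrt n .
\]
\item\label{dig2} For every $x\in S$ there is a set $K_x$ of at most $24\log(2|S|)$ integers such that both $\Delta(x+\lambda_j)-\Delta(x)$ and $\Delta(x)-\Delta(x-\lambda_j)$ are positively led whenever the scale of $\lambda_j$ is not in $K_x$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $x\in\Gamma$ let $\dist(x,S)$ be the least number of steps $\pm\lambda_j$ leading from $S$ to $x$. At most $(2n)^r|S|$ points are at distance $r$, so $\sum_x(4n)^{-\dist(x,S)}\le2|S|$. Let $w$ be the probability measure on $\Gamma$ proportional to $(4n)^{-\dist(x,S)}$, regarded as a measure on $\R$. Then
\begin{equation}\label{eq:w}
w(x)\ge\frac1{2|S|}\quad(x\in S),\qquad\qquad w(x\pm\lambda_j)\ge\frac{w(x)}{4n}\quad(x\in\Gamma).
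\end{equation}
Let $\omega$ be uniformly distributed in $\R/2^{k_N+6}\Z$. For $k\le k_N+6$ we call the intervals $\omega+2^k[m,m+1)$, $m\in\Z$, the $k$-cells, and we denote by $I_k(x)$ the $k$-cell containing $x$. Given $k_1\le k\le k_N$, let $I_k^-(x)$ and $I_k^+(x)$ be the parts of $I_{k+6}(x)$ to the left and to the right of $I_k(x)$. For $x\in\Gamma$ and a probability measure $v$ on $\Gamma$ which charges every point, put
\[
\delta_k(v,\omega,x)=\frac{v(I_k^-(x))-v(I_k^+(x))}{v(I_{k+6}(x))}\in[-1,1].
\]
We define
\[
\Delta(x)=\big(\E_\omega\,\delta_{k_j}(w,\omega,x)\big)_{j=1}^N .
\]

\ref{dig1} Let $w'(x)=w(x+\lambda)$. Then $\delta_k(w,\omega+\lambda,x+\lambda)=\delta_k(w',\omega,x)$, and $\omega+\lambda$ has the same distribution as $\omega$. Therefore
\begin{equation}\label{eq:jensen}
|\Delta(x+\lambda)-\Delta(x)|^2\le\E_\omega\sum_{k=k_1}^{k_N}\big|\delta_k(w',\omega,x)-\delta_k(w,\omega,x)\big|^2 .
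\end{equation}
Fix $\omega$. For a $(k+6)$-cell $I$ which meets $\Gamma$, let $p_I$ and $p'_I$ be the probability vectors $(w(J)/w(I))_J$ and $(w'(J)/w'(I))_J$, where $J$ runs over the $k$-cells in $I$. Their affinity $\alpha(I)\in(0,1]$ is defined by
\begin{equation}\label{eq:affinity}
\sum_{J\subset I}\sqrt{w(J)w'(J)}=\alpha(I)\sqrt{w(I)w'(I)} .
\end{equation}
For $I=I_{k+6}(x)$ the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:hellinger}
\big|\delta_k(w',\omega,x)-\delta_k(w,\omega,x)\big|^2\le\|p_I-p_I'\|_1^2\le\big(2-2\alpha(I)\big)\big(2+2\alpha(I)\big)\le8\log\frac1{\alpha(I)} .
\end{equation}
For $0\le r\le5$ let $\Pi_r(\omega,x)$ be the product of the numbers $1/\alpha(I_{k+6}(x))$ over all $k\in[k_1,k_N]$ with $k\equiv r\pmod 6$. We claim that
\begin{equation}\label{eq:product}
\sum_{x\in\Gamma}w(x)\,\Pi_r(\omega,x)\le2\sqrt n .
\end{equation}
This is clear if the product is empty. Otherwise let $k'$ and $k''$ be the least and the greatest $k$ occurring in it. The function $\Pi_r(\omega,\cdot)$ takes a constant value $\Pi_r(J)$ on each $k'$-cell $J$ which meets $\Gamma$. Using \eqref{eq:affinity} for $k=k',k'+6,\dots,k''$ in turn, the factors cancel one by one, and we arrive at
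\[
\sum_{J}\Pi_r(J)\sqrt{w(J)w'(J)}=\sum_{I}\sqrt{w(I)w'(I)}\le1,
\]
where $I$ runs over the $(k''+6)$-cells. By \eqref{eq:w} we have $w'(J)\ge w(J)/(4n)$, and \eqref{eq:product} follows.

Finally, \eqref{eq:jensen}, \eqref{eq:hellinger} and Jensen's inequality yield
\[
\exp\Big(\frac{|\Delta(x+\lambda)-\Delta(x)|^2}{48}\Big)\le\exp\Big(\E_\omega\frac16\sum_{r=0}^5\log\Pi_r(\omega,x)\Big)\le\E_\omega\frac16\sum_{r=0}^5\Pi_r(\omega,x).
\]
We integrate with respect to $w$, and use \eqref{eq:product} and the first inequality in \eqref{eq:w}.

\ref{dig2} Fix $x\in S$ and put $\pi_k=w(I_k(x))/w(I_{k+6}(x))$. Telescoping in each residue class modulo $6$ we obtain, for every $\omega$,
\[
\sum_{k=k_1}^{k_N}(1-\pi_k)\le\sum_{k=k_1}^{k_N}\log\frac1{\pi_k}\le6\log\frac1{w(x)}\le6\log(2|S|).
\]
Hence the set $K_x$ of those $k\in[k_1,k_N]$ for which $\E_\omega\pi_k<3/4$ has at most $24\log(2|S|)$ elements.

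Suppose that $\lambda=\lambda_j$ has scale $k\notin K_x$, and let $k\le l\le k_N$. The points $x$ and $x+\lambda$ lie in different $(l+6)$-cells with probability $\lambda/2^{l+6}<1/32$. Outside this event
\[
\delta_l(w,\omega,x+\lambda)-\delta_l(w,\omega,x)\ge0,
\]
because $\delta_l(w,\omega,\cdot)$ is non-decreasing on each $(l+6)$-cell. For $l=k$ this difference is then even at least $\pi_k$, since $\lambda\ge2^k$ implies that $I_k^-(x+\lambda)$ contains both $I_k^-(x)$ and $I_k(x)$. On the exceptional event the difference is at least $-2$. So the coordinate of $\Delta(x+\lambda)-\Delta(x)$ which belongs to the scale $k$ lies in $[\frac34-\frac3{32},2]$, and all later coordinates are at least $-\frac1{16}$. This vector is therefore positively led. The argument for $x-\lambda$ is the same, with left and right exchanged.
\end{proof}

\subsection{Expansion}

We now put the two propositions together.

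\begin{proof}[Proof of Theorem~\ref{thm:sine}]
We may assume that $\sum a_j=1$. Write $f(t)=\sum a_j\sin\lambda_jt$ and $\varepsilon=\sup_t|f(t)|$. Parseval's identity gives $1/\varepsilon\le\sqrt{2n}$, so we may also assume that $n$ is large. For $u>0$
\[
\sum_ja_j\frac{u\lambda_j}{u^2+\lambda_j^2}=\int_0^\infty f(t)\,ue^{-ut}\,dt\le\varepsilon .
\]
All terms on the left are non-negative, and taking $u=2^k$ we see that no scale carries much mass:
\begin{equation}\label{eq:scale}
\sum_{2^k\le\lambda_j<2^{k+1}}a_j\le\frac52\,\varepsilon\qquad(k\in\Z).
\end{equation}
Take $\Phi$ from Proposition~\ref{prop:sign}, with $N$ the number of scales and $d=96\log n$. Then
\[
\|\Phi\|_B\le W:=\exp\big(C\sqrt{\log n}\,(\log\log n)^2\big),
\]
and $1\le W\le n/8$ as $n$ is large. For a finite non-empty $S\subset\Gamma$ let $S'=S+\{0,\pm\lambda_1,\dots,\pm\lambda_n\}$. We claim that
\begin{equation}\label{eq:expansion}
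|S'|\ge\frac{|S|}{4\varepsilon^2W^2}\qquad\text{whenever}\qquad480\,\varepsilon W\log(2|S|)\le1 .
\end{equation}
To see this, take $\Delta$ from Proposition~\ref{prop:digits} and consider
\[
A=\frac1{2|S|}\sum_{x\in S}\sum_{j=1}^na_j\Big(\Phi\big(\Delta(x+\lambda_j)-\Delta(x)\big)-\Phi\big(\Delta(x-\lambda_j)-\Delta(x)\big)\Big).
\]
This is the average of $\pm\Phi(\Delta(x\pm\lambda_j)-\Delta(x))$ over the triples $(x,j,\pm)$, with weights $a_j/(2|S|)$. Call a triple bad if $|\Delta(x\pm\lambda_j)-\Delta(x)|^2>d$ or if the scale of $\lambda_j$ is in $K_x$. By Proposition~\ref{prop:digits}, Markov's inequality and \eqref{eq:scale}, the total weight $\theta$ of the bad triples satisfies
\[
\theta\le\frac{4\sqrt n}{n^2}+60\,\varepsilon\log(2|S|)\le\frac1n+\frac1{8W}\le\frac1{4W}.
\]
For all other triples the real part of $\pm\Phi(\Delta(x\pm\lambda_j)-\Delta(x))$ is at least $1$, by Proposition~\ref{prop:sign}. Hence
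\[
\re A\ge1-\theta-\theta W\ge\tfrac12 .
\]
For an upper bound, let $u,v$ be finitely supported functions on $\Gamma$, and put $U(t)=\sum u(x)e^{ixt}$ and $V(t)=\sum v(x)e^{ixt}$. The mean value of $-2ifU\overline V$ over $\R$ equals
\[
\sum_{x\in\Gamma}\sum_{j=1}^na_j\big(u(x+\lambda_j)-u(x-\lambda_j)\big)\overline{v(x)},
\]
so this sum has modulus at most $2\varepsilon\|u\|_2\|v\|_2$. We apply this to $u=1_{S'}e^{i\xi\cdot\Delta}$ and $v=1_Se^{i\xi\cdot\Delta}$, and integrate over $\xi\in\R^N$ with respect to the measure which represents $\Phi$. The result is
\[
|A|\le\varepsilon W\sqrt{|S'|/|S|},
\]
and this proves \eqref{eq:expansion}.

Let $\rho=\big(480\,\varepsilon W\log(2n+1)\big)^{-1}$. If $\rho<1$, then $1/\varepsilon\le480\,W\log(2n+1)$ and we are done. Otherwise $r=\lfloor\rho\rfloor$ satisfies $\rho/2\le r\le1/\varepsilon\le n$. Define $S_0=\{0\}$ and $S_{q+1}=S_q'$. For $q<r$ we have $2|S_q|\le(2n+1)^r$, so that \eqref{eq:expansion} applies to $S_q$. On the other hand, each element of $S_r$ is the sum of a multiset of $r$ elements of $\{0,\pm\lambda_1,\dots,\pm\lambda_n\}$. Consequently
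\[
\big(4\varepsilon^2W^2\big)^{-r}\le|S_r|\le\binom{2n+r}{r}\le\Big(\frac{3en}r\Big)^r .
\]
Thus $\rho\le2r\le24e\,n\,\varepsilon^2W^2$, which means that $\varepsilon^{-3}\le CnW^3\log n$. This completes the proof.
\end{proof}

\section{Partial sums}

Without a restriction on the signs of the coefficients the situation is quite different, and the bound $\sqrt n$ given by Parseval's identity is almost attained.

\begin{theorem}\label{thm:partial}
For every $n\ge3$ there are integers $0\le m_1<\dots<m_n$ and a polynomial $P(z)=\sum_{j=1}^nc_jz^{m_j}$ such that $|P|\le1$ on the closed unit disc and
\[
\max_{N\le n}\Big|\sum_{j=1}^Nc_j\Big|\ge\sqrt n\,\exp\big(-C(\log n)^{2/3}\log\log n\big).
\]
\end{theorem}

We will add up about $\sqrt n$ pieces, each having about $\sqrt n$ terms and contributing $1$ to the partial sum. The difficulty is to keep the sum of their moduli small at every point.

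\subsection{Random tests}

Let $q$ be a large integer and put
\[
b=2^q,\qquad H=q^2,\qquad M=b!,\qquad R=b^2M .
\]
We consider the tree of all words $v=v_1\cdots v_k$ of length $|v|=k\le H$ in the letters $1,\dots,b$. We write $u\preceq v$ if $u$ is a non-empty initial segment of $v$ (possibly $v$ itself). The set of left siblings of $v$ and of its ancestors is
\[
E(v)=\{v_1\cdots v_{i-1}a\colon1\le i\le k,\ 1\le a<v_i\}.
\]
It has at most $bH$ elements, and it can only grow when we pass from a vertex to a child. Each non-empty word $u$ carries a variable $x_u\in\R/\Z$. We write $x=(x_u)_u$, $e(\theta)=e^{2\pi i\theta}$, and $\|\theta\|$ for the distance from $\theta$ to $\Z$. A vertex $v$ is \emph{quiet} at $x$ if
\[
\|Mx_r\|\le1/b\qquad\text{for all }r\in E(v),
\]
and \emph{noisy} otherwise. To detect noise we use the normalised Fej\'er kernel
\[
F(\theta)=\Big|\frac1b\sum_{k=0}^{b-1}e(k\theta)\Big|^2=\frac1b\sum_{|k|<b}\Big(1-\frac{|k|}b\Big)e(k\theta),
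\]
for which $0\le F\le F(0)=1$. If $|u|\ge q$, let $u^*$ be the ancestor of $u$ of length $|u|-q$, and put
\[
h_u(x)=F\Big(\sum_{r\in E(u^*)}c_{u,r}\,x_r\Big)
\]
with integers $c_{u,r}\in\{1,\dots,R\}$ still to be chosen. If $|u|<q$, put $h_u=1$. The delay of $q$ generations makes $b^q$ tests depend on the same few variables, so that no choice of $x$ can deceive many of them.

For a vertex $v'$ which is not a leaf let $G_{v'}$ be the sum of $h_u$ over the $b$ children $u$ of $v'$. For $|v|\le H-q$ let $T(v)$ be the set of descendants of $v$ of length $|v|+q-1$.

\begin{lemma}\label{lem:tests}
If $q$ is large enough, the integers $c_{u,r}$ can be chosen so that
\[
Y_v(x):=\sum_{v'\in T(v)}\big(G_{v'}(x)-H\big)_+\le2b^4
\]
for all $v$ with $|v|\le H-q$ and all $x$ at which $v$ is noisy.
\end{lemma}

\begin{proof}
Choose the $c_{u,r}$ independently and uniformly in $\{1,\dots,R\}$. Fix $v$ and $x$, and some $r\in E(v)$ with $\|Mx_r\|>1/b$. Every $1\le k<b$ divides $M$, and so $\|kx_r\|\ge1/(bM)$. Hence, if $u^*=v$,
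\[
\big|\E\,e(kc_{u,r}x_r)\big|\le\frac1{2R\|kx_r\|}\le\frac1{2b}.
\]
The coefficients of $F$ are non-negative with sum $1$, and the constant one is $1/b$. By independence, $\E h_u(x)\le2/b$. Since $e^h\le1+2h$ for $0\le h\le1$, we get $\E\exp G_{v'}(x)\le(1+4/b)^b\le e^4$ for $v'\in T(v)$. These variables are independent, so for large $q$
\[
\E\exp Y_v(x)\le\big(1+e^{4-H}\big)^{b^{q-1}}\le\exp\big(2^{q^2}e^{4-q^2}\big)\le e .
\]
Thus $Y_v(x)>b^4$ has probability at most $e^{1-b^4}$.

The function $Y_v$ depends only on the variables $x_r$ with $r\in E(v)$. As $|F'|\le2\pi b$, it is Lipschitz for the maximum metric with constant $\kappa=7b^{q+2}HR$, whatever the $c_{u,r}$ are. For large $q$ we have $\log\kappa\le b^2$. Divide $(\R/\Z)^{E(v)}$ into at most $\kappa^{bH}\le e^{b^3H}$ cubes of side $1/\kappa$. In each cube which contains a point at which $v$ is noisy, select one such point; this selection does not involve the $c_{u,r}$. The tree has at most $2b^H$ vertices, and
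\[
2b^H\,e^{b^3H}\,e^{1-b^4}<1
\]
for large $q$. So there is a choice of the $c_{u,r}$ for which $Y_v\le b^4$ at all selected points, for all $v$. Then $Y_v(x)\le b^4+1$ whenever $v$ is noisy at $x$.
\end{proof}

We fix such a choice and define
\[
U_v(x)=\prod_{u\preceq v}\big(1-e(Mx_u)\big)\,h_u(x).
\]
The first factors control the quiet vertices, and the second ones the noisy vertices.

\begin{lemma}\label{lem:l1}
If $q$ is large enough, then $\sum_{|v|=H}|U_v(x)|\le(24H)^H$ for every $x$.
\end{lemma}

\begin{proof}
Fix $x$ and let $Z_k=\sum_{|v|=k}|U_v(x)|$. Passing to a child multiplies $|U_v(x)|$ by at most $2$, and so $Z_k\le(2b)^k$.

The parent of a quiet vertex is quiet. Among the quiet children $u$ of a given vertex, all but the last one are left siblings of the last one, and hence satisfy $|1-e(Mx_u)|\le2\pi/b$. The sum of $|1-e(Mx_u)|$ over all quiet children is therefore at most $2\pi+2\le9$. By induction, the quiet vertices contribute at most $9^k$ to $Z_k$.

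Let $0\le k\le H-q$. The descendants of the quiet vertices of length $k$ contribute at most $(2b)^q9^k$ to $Z_{k+q}$. By Lemma~\ref{lem:tests}, the descendants of a noisy vertex $v$ of length $k$ contribute at most
\[
2\sum_{v'\in T(v)}|U_{v'}(x)|\,G_{v'}(x)\le2H\sum_{v'\in T(v)}|U_{v'}(x)|+2^q\,|U_v(x)|\cdot2b^4 .
\]
Since $2^qb^4=32^q$, we obtain
\[
Z_{k+q}\le(2b)^q9^k+2HZ_{k+q-1}+2\cdot32^qZ_k .
\]
This implies $Z_k\le(2b)^q(6H)^k$ for all $k\le H$. Indeed, the estimate is trivial for $k<q$, and the inductive step only requires that $9\le6H$ and
\[
(6H)^{-q}+\frac13+2\Big(\frac{32}{6H}\Big)^q\le1 .
\]
It remains to note that $(2b)^q\le4^H$.
\end{proof}

\subsection{Ordering the frequencies}

We now go back to one variable.

\begin{proof}[Proof of Theorem~\ref{thm:partial}]
We may assume that $n$ is large. Number the non-empty words by $\nu(u)=1,2,\dots$, going through the tree from left to right and listing each vertex immediately after all its descendants. For every leaf $v$ we then have
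\[
\nu(r)<\nu(v)\quad\text{for }r\in E(v),\qquad\qquad\nu(u)\ge\nu(v)\quad\text{for }u\preceq v.
\]
Let $A=(bH)^2R+1$ and $x(t)=\big(A^{2\nu(u)}t\big)_u$, and define the trigonometric polynomial
\[
f(t)=\sum_{|v|=H}e\big(-A^{2\nu(v)-1}t\big)\,U_v(x(t)).
\]
By Lemma~\ref{lem:l1} we have $|f|\le(24H)^H$. Each $U_v$ has at most $(4b)^H$ terms, so $f$ has at most $(4b^2)^H=4^{q^3+q^2}$ terms.

Fix a leaf $v$. All frequencies of $\prod_{u\preceq v}h_u(x(t))$ have modulus at most
\[
H\cdot b\cdot bH\cdot R\cdot A^{2\nu(v)-2}<A^{2\nu(v)-1}.
\]
Hence all frequencies of
\[
f_v(t)=e\big(-A^{2\nu(v)-1}t\big)\prod_{u\preceq v}h_u(x(t))
\]
lie in the open interval $(-2A^{2\nu(v)-1},0)$. The summand of $f$ which belongs to $v$ is the product of $f_v(t)$ and $\prod_{u\preceq v}\big(1-e(MA^{2\nu(u)}t)\big)$. The latter has constant term $1$, and all its other frequencies are at least $A^{2\nu(v)}\ge2A^{2\nu(v)-1}$. So the part of $f$ with negative frequencies is exactly $\sum_vf_v$, and its value at $t=0$ is $b^H=2^{q^3}$.

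Given $n$, let $q$ be the largest integer with $4^{q^3+q^2}\le n$. Then $2^{q^3}\ge2^{-Cq^2}\sqrt n$ and $q\le(\log n)^{1/3}$, while $(24H)^H\le\exp(Cq^2\log q)$. We divide $f$ by $(24H)^H$, multiply it by a high power of $z=e(t)$, and add terms with coefficient $0$ until there are $n$ of them. By the maximum principle this is the desired polynomial.
\end{proof}

\section{Abscissas}

We now transfer both results to general Dirichlet series.

\subsection{The maximal gap}

The next theorem shows that the constant $1/2$ in \eqref{eq:half} remains optimal when $\sigma_a$ is replaced by $\sigma_u$, or even by $\sigma_c$.

\begin{theorem}\label{thm:gap}
Let $\mu$ be a frequency with $0<L=L(\mu)<\infty$. Then there are a frequency $\lambda$ with $\lambda_n-\mu_n\to0$ (so that $L(\lambda)=L$) and series $D_1\in\mathcal{D}_\infty^{\ext}(\lambda)$ and $D_2\in\mathcal{D}_\infty(\lambda)$ such that
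\begin{enumerate}[(i)]
\item $\sigma_b^{\ext}(D_1)=0$ and $\sigma_c(D_1)=L/2$,
\item $\sigma_b(D_2)=0$ and $\sigma_u(D_2)=L/2$.
\end{enumerate}
\end{theorem}

We isolate the block construction, since we need it twice.

\begin{lemma}\label{lem:blocks}
Let $\gamma>0$, and let $\mu$ be a frequency with $0<L=L(\mu)<\infty$. Suppose that for all large $n$ there is a polynomial $P_n(z)=\sum_{j=1}^nc_jz^{m_j}$, $m_1<\dots<m_n$, which is bounded by $1$ on the unit disc and satisfies $\max_N|\sum_{j\le N}c_j|\ge n^{\gamma-o(1)}$. Then there are a frequency $\lambda$ with $\lambda_n-\mu_n\to0$ and series $D_1\in\mathcal{D}_\infty^{\ext}(\lambda)$ and $D_2\in\mathcal{D}_\infty(\lambda)$ with
\[
\sigma_c(D_1)\ge\gamma L\qquad\text{and}\qquad\sigma_u(D_2)\ge\gamma L .
\]
If the coefficients of each $P_n$ are real and change sign only once, then those of $D_1$ are real and change sign at most $2x$ times in the range $\lambda_n\le x$.
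\end{lemma}

\begin{proof}
The number of $\mu_n<X$ is at most $e^{(L+o(1))X}$, with equality along a sequence of integers $X$. For such an $X$ cut $[0,X)$ into $X^2$ intervals of length $1/X$. One of them contains $e^{(L+o(1))X}$ terms of $\mu$, and the upper bound forces its left end point to be $(1+o(1))X$. Passing to a subsequence we find intervals $[x_k,x_k+\delta_k)$, containing $n_k$ terms of $\mu$, such that
\[
x_k\ge k,\qquad x_{k+1}\ge x_k+1,\qquad1\ge\delta_k\to0,\qquad\frac{\log n_k}{x_k}\to L .
\]
Let $m_1<\dots<m_{n_k}$ be the exponents of $P_{n_k}$, and choose $\theta_k>0$ with $\theta_km_{n_k}<\min\{\delta_k,1/n_k\}$. We replace the terms of $\mu$ in the $k$th interval by the numbers $x_k+\theta_km_j$, and keep all other terms. This defines $\lambda$.

Given numbers $\zeta_k\in\mathbb{T}$, the series
\begin{equation}\label{eq:blocks}
\sum_{k=1}^\infty k^{-2}e^{-x_ks}P_{n_k}\big(\zeta_ke^{-\theta_ks}\big)
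\end{equation}
converges uniformly on $[\re>0]$ to a bounded holomorphic function. Expanding the blocks we get a $\lambda$-Dirichlet series with bounded coefficients. It converges absolutely to the same function on $[\re>L]$, and so belongs to $\mathcal{D}_\infty^{\ext}(\lambda)$. Since $|c_j|\le1$ and $|e^{-\theta_km_js}-1|\le|s|/n_k$ for $\re s>0$, each partial sum of $P_{n_k}(\zeta_ke^{-\theta_ks})$ differs by at most $|s|$ from the corresponding partial sum of $P_{n_k}(\zeta_k)$.

Let $D_1$ be the series obtained with $\zeta_k=1$. At a real point $0<\sigma<\gamma L$ its $k$th block has a partial sum of modulus at least
\[
k^{-2}e^{-\sigma x_k}\big(n_k^{\gamma-o(1)}-\sigma\big),
\]
which tends to infinity. Hence $D_1$ diverges at $\sigma$. The statement on changes of sign follows from $x_k\ge k$.

To define $D_2$ we use \eqref{eq:RM}, and choose $\zeta_k$ so that all partial sums of $P_{n_k}(\zeta_k)$ have modulus at most $C\log(2n_k)$. For fixed $s\in[\re>0]$ the partial sums of the $k$th block are then bounded by $e^{-x_k\re s}(C\log(2n_k)+|s|)$, which tends to $0$. As \eqref{eq:blocks} converges, $D_2\in\mathcal{D}_\infty(\lambda)$. Finally choose $t_k\in\R$ with $\zeta_ke^{-i\theta_kt_k}=1$. The partial sums of the $k$th block of $D_2$ at $\sigma+it_k$ have the same moduli as those of $D_1$ at $\sigma$. So $D_2$ does not converge uniformly on $[\re=\sigma]$ if $0<\sigma<\gamma L$.
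\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
By Theorem~\ref{thm:partial} the lemma applies with $\gamma=1/2$. Together with \eqref{eq:half} it gives
\[
\frac L2\le\sigma_c(D_1)\le\sigma_b^{\ext}(D_1)+\frac L2\le\frac L2
\qquad\text{and}\qquad
\frac L2\le\sigma_u(D_2)\le\sigma_b(D_2)+\frac L2\le\frac L2,
\]
so equality holds throughout.
\end{proof}

Let us restate this for the spaces studied in \cite{DFSS}. Write $\tau_\sigma D=\sum a_ne^{-\lambda_n\sigma}e^{-\lambda_ns}$. The space $\mathcal{D}_{\infty,+}(\lambda)$ consists of all $D$ with $\sigma_b(D)\le0$, and $\mathcal{H}_{\infty,+}(\lambda)$ of all $D$ with $\tau_\sigma D\in\mathcal{H}_\infty(\lambda)$ for every $\sigma>0$. Here $\mathcal{H}_\infty(\lambda)$ may be described as the space of Dirichlet series of bounded, holomorphic, almost periodic functions on $[\re>0]$ with exponents in $\lambda$ (see \cite[Theorem~3.1]{DFSS}). The two spaces coincide exactly when Bohr's theorem holds, and we can now say how far apart they may be.

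\begin{corollary}
If $L(\lambda)<\infty$, then $\tau_\sigma\big(\mathcal{H}_{\infty,+}(\lambda)\big)\subset\mathcal{D}_{\infty,+}(\lambda)$ for every $\sigma\ge L(\lambda)/2$. For the frequencies constructed in Theorem~\ref{thm:gap} this inclusion fails for every $\sigma<L(\lambda)/2$.
\end{corollary}

\begin{proof}
Series in $\mathcal{H}_\infty(\lambda)$ have square summable coefficients. So $\sigma_a(D)\le L(\lambda)/2$ for all $D\in\mathcal{H}_{\infty,+}(\lambda)$, which gives the inclusion. On the other hand $D_1\in\mathcal{H}_\infty(\lambda)$, because \eqref{eq:blocks} converges uniformly on $[\re>0]$, and $\sigma_c(\tau_\sigma D_1)=L(\lambda)/2-\sigma$.
\end{proof}

\subsection{Changes of sign}

For a series $D$ with real coefficients let $V_D(x)$ be the number of changes of sign in the sequence of non-zero $a_n$ with $\lambda_n\le x$. We finish by showing that a gap larger than $L(\lambda)/3$ requires exponentially many of them.

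\begin{theorem}\label{thm:signs}
Let $L(\lambda)<\infty$, and let $D$ be a somewhere convergent $\lambda$-Dirichlet series with real coefficients such that $\log(1+V_D(x))=o(x)$. Then
\[
\sigma_a(D)\le\sigma_b^{\ext}(D)+\frac{L(\lambda)}3 .
\]
Conversely, for every frequency $\mu$ with $0<L(\mu)<\infty$ there are a frequency $\lambda$ with $\lambda_n-\mu_n\to0$ and a real $\lambda$-Dirichlet series $D$ with $V_D(x)\le2x$, $\sigma_b^{\ext}(D)=0$ and $\sigma_c(D)=L(\lambda)/3$.
\end{theorem}

We first extend Theorem~\ref{thm:sine} to several changes of sign. Let $K(n)=n^{1/3+o(1)}$ denote the constant in that theorem.

\begin{lemma}\label{lem:changes}
Let $n\ge3$ and $p(t)=\sum_{j=1}^na_je^{i\lambda_jt}$, where $\lambda_1<\dots<\lambda_n$ and the $a_j$ are real with at most $q$ changes of sign. Then
\[
\sum_{j=1}^n|a_j|\le C(q+1)^2K(n)\sup_{t\in\R}|p(t)| .
\]
\end{lemma}

\begin{proof}
Assume that $\sup|p|=1$. Choose a non-empty set $\Xi$ of at most $q+1$ real numbers, none of them a $\lambda_j$, such that the coefficients do not change sign within any component of $\R\setminus\Xi$. Fix $\xi\in\Xi$, and let $J$ be the set of those $j$ for which $\xi$ is a point of $\Xi$ nearest to $\lambda_j$. It suffices to prove that $\sum_{j\in J}|a_j|\le C(q+1)K(n)$. Multiplying $p$ by $e^{-i\xi t}$ we may assume that $\xi=0$.

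The frequencies are covered by the shells $\{2^k\le|x|<2^{k+1}\}$, with $k$ in a finite interval of integers. Call $k$ exceptional if some point of $\Xi$ has modulus in $[2^{k-1},2^{k+2}]$. There are at most $4q$ exceptional $k$, and the others form at most $4q+1$ runs of consecutive integers.

If $j\in J$ and $\lambda_j$ lies in the $k$th shell, then $(\lambda_j-2^k,\lambda_j+2^k)$ does not meet $\Xi$. We apply \eqref{eq:mult} to the triangle function on this interval and evaluate at $t=0$. It follows that $\sum_{|\lambda_l-\lambda_j|\le2^{k-1}}|a_l|\le2$. The shell consists of four intervals of length $2^{k-1}$, so it contributes at most $8$ to $\sum_{j\in J}|a_j|$. This takes care of the exceptional shells.

Now let $k,\dots,l$ be a run. The trapezoid $\tau(x)=2(1-|x|/2)_+-(1-|x|)_+$ has norm at most $3$ in $B(\R)$. The function $\varphi(x)=\tau(2^{-l-1}x)-\tau(2^{1-k}x)$ is non-negative, equals $1$ on the shells of the run, and is supported in $\{2^{k-1}\le|x|\le2^{l+2}\}$, a set which does not meet $\Xi$. By \eqref{eq:mult} the sum $\sum a_j\varphi(\lambda_j)e^{i\lambda_jt}$ is bounded by $6$, and its coefficients have constant sign on each side of $0$. If the two signs agree, then $t=0$ gives $\sum|a_j|\varphi(\lambda_j)\le6$. If they differ, then the imaginary part of the sum is $\pm\sum|a_j|\varphi(\lambda_j)\sin(|\lambda_j|t)$, and Theorem~\ref{thm:sine} gives $\sum|a_j|\varphi(\lambda_j)\le6K(n)$. Summing over the runs completes the proof.
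\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:signs}]
Real translations do not affect $V_D$, so for the first part it is enough to show that $\sigma_a(D)\le L(\lambda)/3$ when $D\in\mathcal{D}_\infty^{\ext}(\lambda)$. The Riesz mean of length $x+1$ has at most $e^{(L(\lambda)+o(1))x}$ terms and $e^{o(x)}$ changes of sign. By \eqref{eq:riesz} and Lemma~\ref{lem:changes},
\[
\sum_{\lambda_n\le x}|a_n|\le(x+1)\sum_{\lambda_n<x+1}|a_n|\Big(1-\frac{\lambda_n}{x+1}\Big)\le e^{(L(\lambda)/3+o(1))x},
\]
and the claim follows.

For the second part let $m=\lfloor n/2\rfloor$, take $k_1<\dots<k_m$ and $C$ as in \eqref{eq:bourgain}, and put
\[
P_n(z)=\frac{z^{k_m}}{2Cm^{2/3}}\sum_{j=1}^m\big(z^{-k_j}-z^{k_j}\big),
\]
adding a term with coefficient $0$ if $n$ is odd. This polynomial is bounded by $1$ on the unit disc, its coefficients change sign once, and the positive ones add up to $m^{1/3}/(2C)$. Lemma~\ref{lem:blocks} with $\gamma=1/3$ provides $\lambda$ and $D\in\mathcal{D}_\infty^{\ext}(\lambda)$ with $V_D(x)\le2x$ and $\sigma_c(D)\ge L(\lambda)/3$. The first part then forces $\sigma_c(D)=L(\lambda)/3$ and $\sigma_b^{\ext}(D)=0$.
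\end{proof}

\end{document}
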